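\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OX}{\mathcal{O}_X}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title[Pure infiniteness is not a homotopy invariant]{Pure Infiniteness of Simple Cuntz-Pimsner Algebras Is Not a Homotopy Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}


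\begin{abstract}
We prove that every Kirchberg algebra satisfying the UCT, and in particular every Cuntz algebra, is homotopy equivalent to a simple, separable, nuclear $C^*$-algebra that is not purely infinite. Hence no homotopy invariant can detect pure infiniteness, $\mathcal{Z}$-stability, or finite nuclear dimension among simple nuclear $C^*$-algebras. In the stable case our examples are Cuntz-Pimsner algebras of $C^*$-correspondences satisfying Condition~(S), and they are obtained by twisting a topological graph for the given Kirchberg algebra by a line bundle. We also characterize the stable, simple, separable, nuclear $C^*$-algebras that have the homotopy type of a Kirchberg algebra.
\end{abstract}

\maketitle

\section{Introduction}

Since Pimsner associated a $C^*$-algebra $\OX$ to a $C^*$-correspondence $X$ over a $C^*$-algebra $A$ \cite{Pim}, his construction has become one of the main sources of simple nuclear $C^*$-algebras, and much is now known about when $\OX$ is simple. Schweizer treated full $C^*$-correspondences with injective left action over unital $C^*$-algebras \cite{Sch}, and Carlsen, Kwa\'sniewski, and Ortega gave criteria in terms of a graph dual to $X$ \cite{CKO}. Ery\"uzl\"u Paulovicks and Tomforde introduced Condition~(S), proved that it implies a Cuntz-Krieger Uniqueness Theorem, and deduced a simplicity criterion that requires neither a unit nor fullness \cite{ET}. Most recently, Mukohara and Suzuki characterized simplicity under standard countability and nondegeneracy hypotheses \cite{MuS}. With these results in hand, the next problem is to identify the simple $C^*$-algebras that arise.

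For graph $C^*$-algebras this problem has a complete solution. A simple graph $C^*$-algebra is either AF or purely infinite (see \cite{KPR}). In the second case it is a \emph{Kirchberg algebra}, meaning that it is simple, separable, nuclear, and purely infinite, and the Kirchberg-Phillips theorem identifies it from its $K$-theory \cite{Phi, Ror2}. Katsura gave sufficient conditions for the $C^*$-algebra of a topological graph to be a Kirchberg algebra, and he showed that every Kirchberg algebra satisfying the universal coefficient theorem (UCT) arises in this way \cite{Kat4}. For a general Cuntz-Pimsner algebra, Pimsner's exact sequences give good access to topological invariants, and the difficult hypothesis to check is pure infiniteness. One would therefore like to know whether enough topological information about a simple nuclear $C^*$-algebra can force it to be purely infinite.

Three earlier results bear on this question. R{\o}rdam constructed a simple nuclear $C^*$-algebra with both a finite and an infinite projection \cite{Ror}. It has the Elliott invariant of a Kirchberg algebra, but the finite projection is recorded by the Murray-von Neumann semigroup, which is a homotopy invariant. Elliott then asked whether a unital simple $C^*$-algebra must be purely infinite when all of its nonzero projections are infinite (\cite[Question~7.7]{Ror}, \cite[Problem~LXXIV]{STW}), and Ma and Zheng have very recently given a nuclear counterexample \cite{MZ}. In the stably finite setting, Toms found two nonisomorphic simple nuclear $C^*$-algebras that agree on every homotopy invariant functor that commutes with countable inductive limits \cite{Tom}. Each of these theorems rules out a particular collection of invariants and leaves open whether a finer homotopy invariant would succeed.

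In this paper we rule out all homotopy invariants, and we do so for every value of the $K$-theory. Our main result, Theorem~\ref{main-thm}, states that \emph{every Kirchberg algebra satisfying the UCT is homotopy equivalent to a simple, separable, nuclear $C^*$-algebra that is not purely infinite}. The equivalence is given by $*$-homomorphisms in both directions, which are unital when the Kirchberg algebra is unital. Thus, for example, neither $\mathcal{O}_2$ nor $\mathcal{O}_\infty$ is determined by its homotopy type among unital, simple, separable, nuclear $C^*$-algebras. To our knowledge, these are the first pairs of homotopy equivalent simple nuclear $C^*$-algebras in which exactly one member absorbs the Jiang-Su algebra $\mathcal{Z}$. The examples lie very close to the class studied by Katsura: in the stable case the Kirchberg algebra is the $C^*$-algebra of a topological graph, and its partner is obtained by twisting the same graph by a line bundle on the edge space.

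In Section~\ref{criterion-sec} we show that a stable, simple, separable, nuclear $C^*$-algebra $B$ is homotopy equivalent to a Kirchberg algebra if and only if $B$ has an endomorphism, homotopic to the identity, whose stationary inductive limit is purely infinite. In Section~\ref{graph-sec} we construct our twisted topological graph and use Condition~(S) to show that its Cuntz-Pimsner algebra is simple. In Section~\ref{Euler-sec} we use Euler classes to show that this algebra is not purely infinite. In Section~\ref{main-sec} we construct a one-parameter semigroup of endomorphisms that eventually undoes the effect of the twist on any given pair of elements, and we deduce the main theorem. We close with two questions.

Several of our ingredients come from earlier work. The use of Euler classes to obstruct comparison in simple $C^*$-algebras is due to Villadsen \cite{Vil}. The device of overwriting finitely many coordinates of an infinite product, twisting by a line bundle, and controlling the Euler class by a matching is R{\o}rdam's \cite{Ror}, and the idea of placing such an obstruction inside a contractible space is Toms's \cite{Tom}. We prescribe $K$-theory as in \cite{Kum} and \cite[Section~3]{Kat4}, and twisted topological graphs were introduced by Li \cite{Li}. The new difficulty is that a homotopy starting at the identity of a simple $C^*$-algebra consists of injective maps, so it cannot come from contracting the vertex space. We overcome this by letting the coordinates of a vertex be functions of time, and deforming the algebra by a semiflow that forgets the past.

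\section{Preliminaries}

We write $\N = \{1, 2, \ldots\}$, and we let $\widetilde{B}$ denote the unitization of a $C^*$-algebra $B$. Two $*$-homomorphisms are \emph{homotopic} if they are joined by a point-norm continuous path of $*$-homomorphisms. Two $C^*$-algebras $B$ and $D$ are \emph{homotopy equivalent} if there are $*$-homomorphisms $\iota : B \to D$ and $\beta : D \to B$ such that $\beta \circ \iota$ and $\iota \circ \beta$ are homotopic to the identity maps.

Let $X$ be a $C^*$-correspondence over $A$ with left action $\phi : A \to \Li(X)$. A \emph{representation} of $X$ in a $C^*$-algebra $B$ consists of a linear map $\psi : X \to B$ and a $*$-homomorphism $\pi : A \to B$ with $\psi(\xi)^*\psi(\eta) = \pi(\langle \xi, \eta \rangle)$ and $\pi(a)\psi(\xi) = \psi(a\xi)$. We regard $A$ as a subalgebra of $\OX$, and we write $S_\xi$ for the image in $\OX$ of a vector $\xi \in X^{\otimes n}$, where $X^{\otimes 0} = A$. The elements $S_\xi S_\eta^*$ span a dense subspace of $\OX$.

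\begin{remark} \label{Toeplitz-rem}
Suppose that $A$ is separable, that $X$ is full and countably generated, and that $\phi^{-1}(\K(X)) = \{0\}$. Then $\OX$ coincides with the Toeplitz algebra of $X$. Thus $\OX$ is universal for all representations of $X$, and it acts faithfully on the Fock module $\F(X) := \bigoplus_{n \geq 0} X^{\otimes n}$ with $S_\xi \eta = \xi \otimes \eta$. Moreover, the inclusion $A \subseteq \OX$ is a $KK$-equivalence \cite[Theorems~3.4 and~4.4]{Pim}. If $A$ is commutative, it follows that $\OX$ satisfies the UCT, and $\OX$ is nuclear by \cite[Section~7]{Kat}.
\end{remark}

\begin{definition}[\cite{ET}]
A vector $\zeta \in X^{\otimes m}$ is \emph{nonreturning} if $S_\zeta^* S_\xi S_\zeta = 0$ for all $\xi \in X^{\otimes n}$ with $1 \leq n < m$. The $C^*$-correspondence $X$ satisfies \emph{Condition~(S)} if for each $a \in A_+$ and $\epsilon > 0$ there are arbitrarily large $m$ and nonreturning vectors $\zeta \in X^{\otimes m}$ of norm one with $\| \langle \zeta, a\zeta \rangle \| > \|a\| - \epsilon$.
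\end{definition}

By \cite[Theorem~4.3]{ET}, if $X$ satisfies Condition~(S) and the only ideals $I$ of $A$ with $\phi(I)X \subseteq XI$ are $\{0\}$ and $A$, then $\OX$ is simple.

\begin{remark} \label{Cuntz-rem}
For positive elements $x, x'$ of a $C^*$-algebra $B$ we write $x \precsim x'$ if $v_n^* x' v_n \to x$ for some sequence $(v_n)$ in $B$. If $\|x - x'\| < \epsilon$, then $(x - \epsilon)_+ \precsim x'$, and if $(x-\epsilon)_+ \precsim x'$ for all $\epsilon > 0$, then $x \precsim x'$ \cite[Section~2]{KR}. A $C^*$-algebra of dimension greater than one is simple and purely infinite if and only if $x \precsim x'$ for all nonzero positive $x, x'$. This property is preserved by stable isomorphism and by inductive limits with injective connecting maps. Every Kirchberg algebra is either unital or stable. See \cite[Section~4.1]{Ror2} for these facts.
\end{remark}

A $*$-homomorphism $\beta : D \to B$ is \emph{full} if $\beta(x)$ generates $B$ as an ideal for every nonzero $x \in D$. We need Kirchberg's classification of $*$-homomorphisms in a form that does not require the codomain to be purely infinite.

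\begin{theorem}[Kirchberg; see {\cite[Theorems~A and~B]{Gab}}] \label{Kirchberg-thm}
Let $D$ be a Kirchberg algebra, and let $B$ be a separable stable $C^*$-algebra containing a full properly infinite projection.
\begin{itemize}
\item[(1)] Every element of $KK(D,B)$ is the class of a full $*$-homomorphism.
\item[(2)] If $\beta, \beta' : D \to B$ are full $*$-homomorphisms with the same $KK$-class, then there is a norm-continuous path $(u_s)_{s \geq 0}$ of unitaries in $\widetilde{B}$ such that $\lim_{s \to \infty} u_s \beta(x) u_s^* = \beta'(x)$ for all $x \in D$.
\end{itemize}
\end{theorem}

The results of \cite{Gab} are stated for nuclear, strongly $\mathcal{O}_\infty$-stable maps. Both properties are automatic here, because $D$ is nuclear and $D \cong D \otimes \mathcal{O}_\infty$. We also use the Kirchberg-Phillips theorem in its usual form: stable Kirchberg algebras that satisfy the UCT and have isomorphic $K$-groups are isomorphic \cite[Theorem~8.4.1]{Ror2}.

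\section{A Homotopy Criterion for Simple $C^*$-algebras} \label{criterion-sec}

For an endomorphism $\alpha$ of a $C^*$-algebra $B$, we let $\varinjlim (B, \alpha)$ denote the limit of the sequence $B \xrightarrow{\alpha} B \xrightarrow{\alpha} \cdots$. For $n \geq 0$ we let $\iota_n : B \to \varinjlim(B,\alpha)$ denote the canonical maps, so that $\iota_{n+1} \circ \alpha = \iota_n$.

\begin{theorem}[A Homotopy Criterion] \label{criterion-thm}
Let $B$ be a nonzero, stable, simple, separable, nuclear $C^*$-algebra. Then the following are equivalent:
\begin{itemize}
\item[(1)] $B$ is homotopy equivalent to a Kirchberg algebra.
\item[(2)] There is an endomorphism $\alpha$ of $B$, homotopic to $\id_B$, such that $\varinjlim(B,\alpha)$ is purely infinite.
\end{itemize}
When \textnormal{(2)} holds, $\varinjlim(B,\alpha)$ is a stable Kirchberg algebra and $\iota_0$ is a homotopy equivalence.
\end{theorem}

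\begin{proof}
An endomorphism of a simple $C^*$-algebra is either zero or isometric, so by continuity any endomorphism homotopic to the identity is isometric. If (1) holds, with homotopy inverse maps $\iota : B \to D$ and $\beta : D \to B$, then $\varinjlim(B, \beta \circ \iota) \cong \varinjlim(D, \iota \circ \beta)$ is purely infinite. This gives (2).

Suppose that (2) holds, and set $D := \varinjlim(B,\alpha)$ and $\iota := \iota_0$. Then $D$ is a Kirchberg algebra, and it is stable by \cite[Corollary~4.1]{HR}. Choose a homotopy $(\alpha_t)_{0 \leq t \leq 1}$ from $\alpha_0 = \id_B$ to $\alpha_1 = \alpha$, and extend it to a continuous path $(\alpha_t)_{t \geq 0}$ satisfying
\begin{equation} \label{path-eq}
\alpha_{t+n} = \alpha_t \circ \alpha^n \qquad \text{for $t \geq 0$ and $n \in \N$.}
\end{equation}
All of the maps $\alpha_t$ and $\iota_n$ are isometric, and we extend them to the unitizations.

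\smallskip

\noindent \emph{Step 1: A right homotopy inverse for $\iota$.}
For any separable $C^*$-algebra $C$, the map $\alpha$ induces the identity on $KK^*(B,C)$. The Milnor $\varprojlim^1$-sequence for inductive limits of separable nuclear $C^*$-algebras \cite[Section~1]{RS} therefore shows that $\iota^* : KK(D,C) \to KK(B,C)$ is bijective. Hence $\iota$ is a $KK$-equivalence.

The universal $C^*$-algebra generated by two isometries with orthogonal ranges is semiprojective \cite{Bla2} and embeds in $D$. Thus it has a nonzero $*$-homomorphism into $\iota_n(B) \cong B$ for some $n$. So $B$ contains a properly infinite projection, which is full by simplicity. By Theorem~\ref{Kirchberg-thm} there are an injective $*$-homomorphism $\beta : D \to B$ whose $KK$-class is inverse to that of $\iota$, and a continuous path of unitaries $u_s \in \widetilde{D}$, such that
\begin{equation} \label{u-eq}
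\lim_{s \to \infty} u_s x u_s^* = \iota(\beta(x)) \qquad \text{for all $x \in D$.}
\end{equation}
Replacing $\beta$ by $\beta \circ \Ad u_0^*$ and $u_s$ by $u_s u_0^*$, we may assume $u_0 = 1$. Then \eqref{u-eq} is a homotopy, parametrized by $[0,\infty]$, from $\id_D$ to $\iota \circ \beta$.

\smallskip

\noindent \emph{Step 2: There is a continuous path of unitaries $v_t \in \widetilde{B}$ with $v_0 = 1$ and}
\begin{equation} \label{v-eq}
\lim_{t \to \infty} v_t \, \alpha_t(\beta(x)) \, v_t^* = \beta(x) \qquad \text{for all $x \in D$.}
\end{equation}
Fix $n \geq 0$, and consider the two $*$-homomorphisms $D \to C([n,n+1],B)$ that send $x$ to the function $t \mapsto \alpha_t(\beta(x))$ and to the constant function $\alpha_n(\beta(x))$, respectively. They are homotopic. They are also full, since $B$ is simple and each $\alpha_t \circ \beta$ is injective. By Theorem~\ref{Kirchberg-thm}(2) there are unitaries $v^n(t,s) \in \widetilde{B}$, depending continuously on $(t,s) \in [n,n+1] \times [0,\infty)$, such that
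$$\lim_{s \to \infty} \Ad v^n(t,s) \big( \alpha_t(\beta(x)) \big) = \alpha_n(\beta(x))$$
uniformly in $t$ for each $x \in D$. In particular, $v^n(n,s)$ asymptotically commutes with $\alpha_n(\beta(D))$. So after replacing $v^n(t,s)$ by $v^n(n,s)^* v^n(t,s)$, we may assume $v^n(n,s) = 1$. Define
$$v(t,s) := v^0(1,s) \, v^1(2,s) \cdots v^{n-1}(n,s) \, v^n(t,s) \qquad \text{for $t \in [n,n+1]$.}$$
Then $v$ is continuous, $v(0,s) = 1$, and $\Ad v(t,s)(\alpha_t(\beta(x))) \to \beta(x)$ as $s \to \infty$, uniformly for $t$ in bounded sets. Let $(x_k)$ be a dense sequence in $D$. Choose $s_n$ so that the error in this limit is less than $1/(n+1)$ whenever $s \geq s_n$, $t \leq n+1$, and $x \in \{x_1, \ldots, x_n\}$. If $s(t)$ is a continuous function with $s(t) \geq s_n$ on $[n,n+1]$, then $v_t := v(t,s(t))$ satisfies \eqref{v-eq}.

\smallskip

\noindent \emph{Step 3: The map $\beta \circ \iota$ is homotopic to $\id_B$.}
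Approximate $(u_s)$ by a piecewise linear path of invertible elements that starts at $1$ and has its vertices in $\bigcup_n \iota_n(\widetilde{B})$, with error tending to zero as $s \to \infty$, and take the unitary part of this path. In this way we may assume, keeping \eqref{u-eq} and $u_0 = 1$, that for each integer $m \geq 0$ there is an $N_m$ with $u_s \in \iota_{N_m}(\widetilde{B})$ for all $s \in [m,m+1]$. Choose a continuous function $t(s)$, tending to infinity, with $t(s) \geq N_m$ on $[m,m+1]$.

Given $s$, write $u_s = \iota_N(y)$ with $N \leq t(s)$ and $y \in \widetilde{B}$, and set $z_s := \alpha_{t(s)-N}(y)$. By \eqref{path-eq} this does not depend on the choice of $N$. Hence $(z_s)$ is a continuous path of unitaries in $\widetilde{B}$ with $z_0 = 1$. Since $\alpha_{t(s)-N}$ and $\iota_N$ are isometric, for $x \in B$ we have
\begin{align*}
\| z_s \alpha_{t(s)}(x) z_s^* - \alpha_{t(s)}(\beta(\iota(x))) \| &= \| y \, \alpha^N(x) \, y^* - \alpha^N(\beta(\iota(x))) \| \\
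&= \| u_s \iota(x) u_s^* - \iota(\beta(\iota(x))) \|,
\end{align*}
and this tends to zero by \eqref{u-eq}. Combining this with \eqref{v-eq}, we see that the continuous path of endomorphisms $\Ad(v_{t(s)} z_s) \circ \alpha_{t(s)}$ converges pointwise to $\beta \circ \iota$. This path starts at $\Ad v_{t(0)} \circ \alpha_{t(0)}$, which is joined to $\id_B$ by $\Ad v_t \circ \alpha_t$ for $0 \leq t \leq t(0)$.
\end{proof}

The next lemma will allow us to pass from stable algebras to unital ones.

\begin{lemma} \label{corner-lem}
Let $\beta : D \to B$ be a homotopy equivalence, let $q \in D$ be a projection, and set $p := \beta(q)$. Then $\beta$ restricts to a homotopy equivalence $qDq \to pBp$ in the category of unital $C^*$-algebras and unital $*$-homomorphisms.
\end{lemma}

\begin{proof}
Suppose that $(h_t)$ is a path of endomorphisms of a $C^*$-algebra $C$ with $h_0 = \id_C$, and that $e \in C$ is a projection. There is a continuous path of unitaries $v_t \in \widetilde{C}$ with $v_0 = 1$ and $h_t(e) = v_t e v_t^*$. Then $\Ad v_t^* \circ h_t$ is a path of unital endomorphisms of $eCe$ starting at the identity. Hence $h_1 : eCe \to h_1(e) C h_1(e)$ is a unital homotopy equivalence.

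Now let $\iota$ be a homotopy inverse of $\beta$, and set $q' := \iota(p)$ and $p' := \beta(q')$. By the previous paragraph, the composite of any two consecutive maps in
$$qDq \xrightarrow{\ \beta \ } pBp \xrightarrow{\ \iota \ } q'Dq' \xrightarrow{\ \beta \ } p'Bp'$$
is a unital homotopy equivalence. The middle map therefore has both a left and a right homotopy inverse. So it is a unital homotopy equivalence, and hence so is the first map.
\end{proof}

\section{A Twisted Topological Graph and Condition~(S)} \label{graph-sec}

Fix a nonempty, second countable, locally compact Hausdorff space $W$. Its only purpose is to prescribe the $K$-theory of our examples.

For $j \in \N$ set $n_j := (2j)^{j^2}$, and let $\Delta_j$ be the compact convex set of positive matrices of trace one in $M_{n_j+1}(\C)$. The elements of $\Delta_j$ of norm one are the rank-one projections. They form a copy of $n_j$-dimensional complex projective space, which we denote by $\PP_j$. If $\rho \in \Delta_j$ and $\|\rho\| > 1/2$, then $\|\rho\|$ is a simple eigenvalue of $\rho$ and all other eigenvalues are less than $1/2$. In this case we let $q(\rho) \in \PP_j$ be the projection onto the top eigenspace, and we note that $q(\rho)$ depends continuously on $\rho$.

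\begin{definition}[Words, sites, and labels]
Let $\Sigma := \{0\} \cup \{ j^+, j^- : j \in \N \}$. We call the elements of $\Sigma$ \emph{letters}, and we say that $0$ has \emph{type} $0$ and that $j^\pm$ has type $j$. Let $\Sigma^*$ be the set of finite words in $\Sigma$, including the empty word $\emptyset$. A \emph{site} is a pair $(\mu,i) \in \Sigma^* \times \N$. For $j \in \N$ set
$$F_j := \{ (\mu,i) : i < j, \ |\mu| < j, \text{ and every letter of $\mu$ has type less than $j$} \}.$$
The sets $F_j$ are finite, and they increase to the set of all sites. For $J = (0,\infty)$ or $J = \R$, let
$$\Lambda(J) := \prod_{(\mu,i)} L^\infty(J, \Delta_i),$$
where $L^\infty(J,\Delta_i)$ is the set of functions in $L^\infty(J, M_{n_i+1}(\C))$ that take values in $\Delta_i$ almost everywhere, with the weak-$*$ topology. Then $\Lambda(J)$ is compact, metrizable, and convex. For $f \in \Lambda(J)$ we call $f_{\mu,i}$ the \emph{label} at the site $(\mu,i)$.
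\end{definition}

Our vertex space is the second countable, locally compact Hausdorff space
$$Y := \R \times W \times \Lambda((0,\infty)).$$
We write its points as $y = (\theta, w, f)$, and we call $\theta$ the \emph{clock} of $y$. It helps to think of $f_{\mu,i}(u)$ as the value that the label will have when the clock reads $\theta + u$.

Choose a sequence $(\delta_j, w_j, c^j)_{j \in \N}$ in $\R \times W \times \Lambda(\R)$ that enters every nonempty open set infinitely often. For each letter $e$ we define a map $\sigma_e : Y \to Y$. Let $\sigma_0(\theta,w,f) := (\theta+1, w, f')$, where $f'_{\mu,i} := f_{0\mu,i}$. For $e = j^\pm$, let $\sigma_e(\theta,w,f) := (\theta + \delta_j, w_j, f')$, where
\begin{equation} \label{sigma-eq}
f'_{\mu,i}(u) := \begin{cases} c^j_{\mu,i}(\theta+u) & \text{if $(\mu,i) \in F_j$ and $\theta + u > -j$,} \\ f_{e\mu,i}(u) & \text{otherwise.} \end{cases}
\end{equation}
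When $\theta < j$ we also define
\begin{equation} \label{rho-eq}
\rho_j(y) := \int_{j-\theta}^{j-\theta+1} f_{\emptyset,j}(u) \, du \ \in \Delta_j.
\end{equation}

\begin{remark} \label{continuity-rem}
The maps $\sigma_e$ and $\rho_j$ are continuous. Indeed, the translates of a fixed $L^1$-function, and its products with the indicator functions of half-lines, depend norm-continuously on the parameter. In addition, $\int f_k h_k \to \int fh$ whenever $f_k \to f$ weak-$*$ in a bounded subset of $L^\infty$ and $h_k \to h$ in $L^1$.
\end{remark}

\begin{definition}[The twisted graph]
Define open subsets of $Y$ by $V_0 := Y$ and
\begin{align*}
V_{j^+} &:= \{ y : \theta < j \text{ and } \|\rho_j(y)\| > 3/4 \}, \\
V_{j^-} &:= \{ y : \theta < j \text{ and } \|\rho_j(y)\| < 1 \} \cup \{ y : \theta < -j^2 - j \}.
\end{align*}
Note that $V_{j^+} \cup V_{j^-} = \{ y : \theta < j \}$. With the conventions of \cite{ET}, let $E$ be the topological graph with
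$$E^0 := Y, \qquad E^1 := \bigsqcup_{e \in \Sigma} \{e\} \times V_e, \qquad r(e,y) := y, \qquad s(e,y) := \sigma_e(y).$$
Let $L_{j^+}$ be the Hermitian line bundle over $V_{j^+}$ whose fiber at $y$ is the range of $q(\rho_j(y))$ in $\C^{n_j+1}$. For every other letter $e$, let $L_e$ be the trivial line bundle over $V_e$. Together these form a line bundle $L$ over $E^1$.
\end{definition}

\begin{definition}[The $C^*$-correspondences]
Let $A := C_0(Y)$. For a letter $e$, let $X_e$ be the space of continuous sections of $L_e$ that vanish at infinity on $V_e$, extended by zero to $Y$. This is a $C^*$-correspondence over $A$ with
$$\langle \xi, \eta \rangle(y) := \langle \xi(y), \eta(y) \rangle \qquad \text{and} \qquad (a \xi a')(y) := a(\sigma_e(y)) \, \xi(y) \, a'(y).$$
We define $X(E,L) := \bigoplus_{e \in \Sigma} X_e$. If every $L_e$ is replaced by the trivial line bundle, we obtain the usual graph correspondence $X(E)$, whose Cuntz-Pimsner algebra is $C^*(E)$.
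\end{definition}

For the rest of this section, $X$ denotes either $X(E,L)$ or $X(E)$. In both cases $X$ is full and countably generated. Its left action is nondegenerate, so $C_c(Y)$ contains an approximate unit for $\OX$.

For a word $\mu = e_1 \ldots e_m$ and $y \in Y$, put $y_0 := y$ and $y_k := \sigma_{e_k}(y_{k-1})$. Let $\sigma_\mu(y) := y_m$, let $V_\mu$ be the open set of those $y$ with $y_{k-1} \in V_{e_k}$ for all $k$, and let $L_\mu$ be the line bundle over $V_\mu$ with fibers $L_{e_m}(y_{m-1}) \otimes \cdots \otimes L_{e_1}(y_0)$. The formula
$$(\xi_m \otimes \cdots \otimes \xi_1)(y) := \xi_m(y_{m-1}) \otimes \cdots \otimes \xi_1(y_0)$$
identifies $X_\mu := X_{e_m} \otimes \cdots \otimes X_{e_1}$ with the continuous sections of $L_\mu$ vanishing at infinity on $V_\mu$. An element $a \in A$ acts on the left of $X_\mu$ as multiplication by $a \circ \sigma_\mu$. With $X_\emptyset := A$, we have $\F(X) = \bigoplus_{\mu \in \Sigma^*} X_\mu$.

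\begin{lemma} \label{reach-lem}
Let $y \in Y$, and let $U \subseteq Y$ be open and nonempty. Then there are infinitely many $j \in \N$ such that $\sigma_{j^+}(y)$ and $\sigma_{j^-}(y)$ both lie in $U$. Consequently, there are infinitely many letters $e$ with $y \in V_e$ and $\sigma_e(y) \in U$.
\end{lemma}

\begin{proof}
By shrinking $U$, we may assume that membership in $U$ depends only on the first two coordinates and on the labels at a finite set $F$ of sites. Let $\theta$ be the clock of $y$. The map $R : \R \times W \times \Lambda(\R) \to Y$ given by
$$R(\delta,w,c) := \big( \theta + \delta, \ w, \ c(\theta + \cdot)|_{(0,\infty)} \big)$$
is continuous and surjective, so $R(\delta_j,w_j,c^j) \in U$ for infinitely many $j$. If $j > |\theta|$ and $F \subseteq F_j$, then $\sigma_{j^\pm}(y)$ agrees with $R(\delta_j,w_j,c^j)$ in the first two coordinates and at the sites in $F$. For such $j$ we also have $y \in V_{j^+} \cup V_{j^-}$.
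\end{proof}

\begin{proposition} \label{simple-prop}
The $C^*$-correspondence $X$ satisfies Condition~(S), and $\phi^{-1}(\K(X)) = \{0\}$. The $C^*$-algebra $\OX$ is simple, separable, nuclear, and stable, it satisfies the UCT, and $K_i(\OX) \cong K_{1-i}(C_0(W))$ for $i = 0,1$.
\end{proposition}

\begin{proof}
If $a \in A$ is nonzero, Lemma~\ref{reach-lem} shows that the restriction of $\phi(a)$ to $X_e$ has norm greater than $\|a\|/2$ for infinitely many $e$. Hence $\phi(a)$ is not compact, and Remark~\ref{Toeplitz-rem} applies. Since $\Lambda((0,\infty))$ is compact and contractible, $A$ is homotopy equivalent to $C_0(\R \times W)$, and this gives the $K$-groups. It remains to prove Condition~(S), simplicity, and stability.

Let $a \in A_+$, $\epsilon > 0$, $m \geq 2$, and $y \in Y$. Applying Lemma~\ref{reach-lem} to $\sigma_0^{m-1}(y)$, we find a letter $e \neq 0$ such that the word $\mu := 0^{m-1}e$ satisfies $y \in V_\mu$ and $a(\sigma_\mu(y)) > \|a\| - \epsilon$. Choose $\zeta \in X_\mu = X_e \otimes X_0^{\otimes (m-1)}$ with $\|\zeta\| = \|\zeta(y)\| = 1$. Then $\| \langle \zeta, a\zeta \rangle \| > \|a\| - \epsilon$. If $\xi \in X^{\otimes n}$ with $1 \leq n < m$, then the $(n+1)$st tensor factor of $\zeta$ lies in $X_0$, whereas that of $\xi \otimes \zeta$ lies in $X_e$. Since $X_0$ and $X_e$ are orthogonal sub-bimodules, $S_\zeta^* S_\xi S_\zeta = 0$. Thus Condition~(S) holds.

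Let $I$ be a nonzero ideal of $A$ with $\phi(I)X \subseteq XI$. Then $\langle \zeta, a\zeta \rangle \in I$ for all $a \in I$ and $\zeta \in X$. By Lemma~\ref{reach-lem} these functions have no common zero in $Y$, so $I = A$. Hence $\OX$ is simple by \cite[Theorem~4.3]{ET}.

By \cite[Theorem~2.1 and Proposition~2.2]{HR}, a separable $C^*$-algebra is stable if every positive element can be approximated by elements $v^*v$ with $(v^*v)(vv^*) = 0$. A positive element $x \in \OX$ can be approximated by elements $x_0 = a_0 x a_0$ with $a_0 \in C_c(Y)_+$. Choose $a_1 \in C_c(Y)_+$ with $a_1 a_0 = a_0$, and regard $a_1$ as a vector $\xi \in X_{0^N}$. Since $\sigma_0^N$ advances the clock by $N$, we have $a_0 \xi = 0$ when $N$ is large. Then $v := S_\xi x_0^{1/2}$ satisfies $v^*v = x_0$ and $x_0 v = 0$. Thus $\OX$ is stable.
\end{proof}

The following is a variant of \cite[Lemma~3.7]{ET}. In our situation it has a short direct proof.

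\begin{lemma} \label{support-lem}
For each nonzero positive $x \in \OX$ there is a nonzero $b \in A_+$ with $b \precsim x$.
\end{lemma}

\begin{proof}
Compression to the summand $A$ of $\F(X)$ defines a conditional expectation $P : \OX \to A$. It annihilates $S_\xi S_\eta^*$ whenever $\xi \in X_\mu$, $\eta \in X_\nu$, and the words $\mu$ and $\nu$ are not both empty. Since $\OX$ acts faithfully on $\F(X)$, there is a finite sum $\xi = \sum_n \xi_n$ with $\xi_n \in X^{\otimes n}$ and $\langle \xi, x\xi \rangle \neq 0$. If $v := \sum_n S_{\xi_n}$, then $P(v^*xv) = \langle \xi, x\xi \rangle$. Replacing $x$ by a multiple of $v^*xv$, we may therefore assume that $\|P(x)\| = 1$.

Choose a finite sum $x_0$ of elements $S_\xi S_\eta^*$ of the above form such that $\|x - P(x) - x_0\| < 1/4$. If $e$ is a letter that occurs in none of the finitely many words involved, then $S_\zeta^* x_0 S_\zeta = 0$ for all $\zeta \in X_e$. By Lemma~\ref{reach-lem} we may choose such an $e$, and a vector $\zeta \in X_e$ of norm one, so that $b_0 := \langle \zeta, P(x) \zeta \rangle$ has norm greater than $1/2$. Then $\|S_\zeta^* x S_\zeta - b_0\| < 1/4$, and $b := (b_0 - 1/4)_+$ has the required properties.
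\end{proof}

\section{The Failure of Pure Infiniteness} \label{Euler-sec}

From now on $X := X(E,L)$. Let
$$Z := \prod_{(\mu,i)} \PP_i.$$
We regard $Z$ as a compact subset of $Y$ by identifying $z \in Z$ with the point $(0, w_1, f)$ for which each label $f_{\mu,i}$ is the constant function $z_{\mu,i}$. For a site $\kappa$, let $H_\kappa$ be the line bundle over $Z$ whose fiber at $z$ is the range of $z_\kappa$. For a finite set $I$ of sites, let $H_I := \bigotimes_{\kappa \in I} H_\kappa$.

Fix a nonzero $h \in C_c(\R \times W)_+$, and define a nonzero element $b \in A_+$ by
\begin{equation} \label{b-eq}
b(\theta,w,f) := h(\theta,w) \left( 1 - \Big\| \int_0^1 f_{\emptyset,1}(u) \, du \Big\| \right).
\end{equation}

\begin{definition}
A word $\mu$ is \emph{visible} if there exists $z \in Z \cap V_\mu$ with $b(\sigma_\mu(z)) \neq 0$.
\end{definition}

The next lemma says that every path from $Z$ to the support of $b$ is twisted at some site, and that no site is used for too many paths.

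\begin{lemma} \label{matching-lem}
To each visible word $\mu$ one can assign a finite set $I_\mu$ of sites and a site $\kappa(\mu) \in I_\mu$ so that the following hold:
\begin{itemize}
\item[(a)] Over $Z \cap V_\mu$ there is a continuous bundle map $L_\mu \to H_{I_\mu}$ that is injective and contractive on each fiber.
\item[(b)] For each site $(\nu,j)$ there are at most $n_j$ visible words $\mu$ with $\kappa(\mu) = (\nu,j)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu = e_1 \ldots e_m$ be visible, and let $j_k$ be the type of $e_k$. For $z \in Z$ put $y_0 := z$ and $y_k := \sigma_{e_k}(y_{k-1})$. The clock $\theta_k$ of $y_k$ does not depend on $z$. Since $Z \cap V_\mu$ is nonempty, we have $\theta_{k-1} < j_k$ whenever $j_k \geq 1$.

Let $0 \leq l \leq m$ and $i \in \N$. Let $O_{l,i}$ be the set of those $u > 0$ for which there is an index $1 \leq k \leq l$ with
\begin{equation} \label{overwrite-eq}
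j_k \geq 1, \qquad (e_{k+1} \ldots e_l, \, i) \in F_{j_k}, \qquad \text{and} \qquad \theta_{k-1} + u > -j_k.
\end{equation}
This set does not depend on $z$. Tracing the label of $y_l$ at the site $(\emptyset,i)$ back through \eqref{sigma-eq}, we find that it equals $z_{e_1 \ldots e_l, \, i}$ outside $O_{l,i}$, and that on $O_{l,i}$ it equals a $\Delta_i$-valued function that does not depend on $z$. Consequently, if $j_k \geq 1$ and $\kappa_k := (e_1 \ldots e_{k-1}, \, j_k)$, then
\begin{equation} \label{convex-eq}
\rho_{j_k}(y_{k-1}) = \lambda_k z_{\kappa_k} + (1-\lambda_k) d_k,
\end{equation}
where $\lambda_k \in [0,1]$ and $d_k \in \Delta_{j_k}$ do not depend on $z$. Here $\lambda_k$ is the measure of the part of the interval of integration in \eqref{rho-eq} that lies outside $O_{k-1,j_k}$. The sites $\kappa_k$ are distinct, and we set
$$I_\mu := \{ \kappa_k : j_k \geq 1, \ e_k = j_k^+, \text{ and } \lambda_k \geq 1/2 \}.$$

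To prove (a), let $z \in Z \cap V_\mu$, suppose that $e_k = j_k^+$, and let $v$ be a unit vector in $L_{e_k}(y_{k-1})$. Then $v$ is an eigenvector of \eqref{convex-eq} with eigenvalue greater than $3/4$, so
$$\lambda_k \big( 1 - \langle v, z_{\kappa_k} v \rangle \big) + (1-\lambda_k) \big( 1 - \langle v, d_k v \rangle \big) < 1/4.$$
If $\lambda_k \geq 1/2$, then $\langle v, z_{\kappa_k} v \rangle > 1/2$. Hence the projection $z_{\kappa_k}$ maps $L_{e_k}(y_{k-1})$ injectively into the fiber of $H_{\kappa_k}$. If $\lambda_k < 1/2$, then $\langle v, d_k v \rangle > 1/2$, so $\|d_k\| > 1/2$ and $q(d_k)v \neq 0$. Hence $q(d_k)$ maps $L_{e_k}(y_{k-1})$ injectively into a line that does not depend on $z$. The remaining tensor factors of $L_\mu$ are trivial, and taking the tensor product of these maps gives (a).

We next define $\kappa(\mu)$. Call a pair $(l,i)$ \emph{damaged} if $O_{l,i}$ meets the interval $(0,(i+1)^2)$. Call an index $k$ \emph{late} if $j_k \geq 1$ and $\theta_{k-1} \geq -j_k^2 - j_k$. If \eqref{overwrite-eq} holds with $u < (i+1)^2$, then $i < j_k$, so that $u < j_k^2$ and $k$ is late. We have therefore shown the following.
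\begin{itemize}
\item[($*$)] If $(l,i)$ is damaged, there is a late index $k \leq l$ with $(e_{k+1} \ldots e_l, \, i) \in F_{j_k}$.
\end{itemize}
The pair $(m,1)$ is damaged. Otherwise the label of $y_m$ at $(\emptyset,1)$ would be a constant rank-one projection on $(0,1)$, and $b(y_m)$ would vanish for all $z$. Apply ($*$) to $(m,1)$ to obtain a late index $k_1$. If $(k_1 - 1, j_{k_1})$ is damaged, apply ($*$) to this pair to obtain a late index $k_2 < k_1$, and continue in this manner. The process ends at a late index $k$ for which $(k-1,j_k)$ is not damaged. Write $j := j_k$.

Since $k$ is late, the interval $(j - \theta_{k-1}, \, j - \theta_{k-1} + 1)$ is contained in $(0,(j+1)^2)$. Hence $\lambda_k = 1$ and $\|\rho_j(y_{k-1})\| = 1$ for all $z \in Z$. Using again that $k$ is late, we see that $y_{k-1} \notin V_{j^-}$ for all $z \in Z$. Thus $e_k = j^+$, and we may define $\kappa(\mu) := \kappa_k \in I_\mu$.

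To prove (b), note that the definition of the sets $F_i$ gives $j_{k_1} < j_{k_2} < \cdots$. So there are at most $j$ of the indices $k_1, k_2, \ldots, k$. It also shows that fewer than $j$ letters lie after position $k_1$, that fewer than $j$ letters lie strictly between any two consecutive indices, and that all of these letters have type less than $j$. Therefore $e_{k+1} \ldots e_m$ is a word of length at most $j^2$ in the $2j-1$ letters of type less than $j$. There are at most $(2j)^{j^2} = n_j$ such words, and $\mu$ is determined by this word together with $\kappa(\mu)$.
\end{proof}

\begin{theorem} \label{not-pi-thm}
Let $b$ be as in \eqref{b-eq}, and let $a \in C_c(Y)$ satisfy $0 \leq a \leq 1$ and $a|_Z = 1$. Then $a \precsim b$ does not hold in $\OX$. In particular, $\OX$ is not purely infinite.
\end{theorem}

\begin{proof}
Suppose that $\|x^* b x - a\| < 1/2$ for some $x \in \OX$. Let $\eta_0$ denote $a$ regarded as a vector in the summand $A$ of $\F(X)$, and set $\eta := b^{1/2} x \eta_0 \in \F(X)$. Then $\| \langle \eta, \eta \rangle - a^3 \| < 1/2$, so $\langle \eta, \eta \rangle$ does not vanish anywhere on $Z$. Write $\eta = \sum_\mu \eta_\mu$ with $\eta_\mu \in X_\mu$. Since $Z$ is compact, there is a finite nonempty set $M$ of words such that the sections $\eta_\mu$ with $\mu \in M$ have no common zero on $Z$, and none of them vanishes identically on $Z$. Each $\eta_\mu$ is the product of $b^{1/2} \circ \sigma_\mu$ with a section of $L_\mu$, so every $\mu \in M$ is visible.

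Apply the bundle map of Lemma~\ref{matching-lem}(a) to $\eta_\mu$, and extend the result by zero to $Z$. The bundle map is contractive, and $\|\eta_\mu(\cdot)\|$ is a continuous function on $Y$ that vanishes outside $V_\mu$. Hence we obtain a continuous section of $H_{I_\mu}$ over $Z$ with the same zeros as $\eta_\mu$. It follows that the vector bundle
$$H := \bigoplus_{\mu \in M} H_{I_\mu}$$
has a nowhere vanishing section over $Z$.

Let $I := \bigcup_{\mu \in M} I_\mu$. By fixing the coordinates outside $I$, we restrict $H$ to the finite product $\prod_{(\nu,j) \in I} \PP_j$. Let $x_\kappa$ be the Euler class of $H_\kappa$ on this space. The monomials $\prod_{(\nu,j) \in I} x_{\nu,j}^{m_{\nu,j}}$ with $0 \leq m_{\nu,j} \leq n_j$ form a basis for the integral cohomology, and all other monomials are zero. The Euler class is multiplicative on direct sums and additive on tensor products of line bundles (see \cite{MS} or \cite[Section~3]{Ror}), so the Euler class of $H$ is
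$$\prod_{\mu \in M} \ \sum_{\kappa \in I_\mu} x_\kappa.$$
When this product is expanded, all coefficients are nonnegative, and the monomial $\prod_{\mu \in M} x_{\kappa(\mu)}$ has a positive coefficient. By Lemma~\ref{matching-lem}(b) this monomial belongs to the basis. Thus the Euler class of $H$ is nonzero, which contradicts the existence of a nowhere vanishing section. The last assertion follows from Remark~\ref{Cuntz-rem}.
\end{proof}

\section{Homotopy Equivalence with Kirchberg Algebras} \label{main-sec}

For $t \geq 0$ define $g_t : Y \to Y$ by
$$g_t(\theta,w,f) := \big( \theta + t, \ w, \ f(\cdot + t) \big).$$
Thus $g_t$ advances the clock by $t$ and discards the values of the labels on $(0,t)$. We have $g_0 = \id_Y$ and $g_{t+t'} = g_t \circ g_{t'}$. The map $(t,y) \mapsto g_t(y)$ is continuous by the argument of Remark~\ref{continuity-rem}. It is proper on $[0,T] \times Y$ for each $T$, because $\Lambda((0,\infty))$ is compact. The time variable enters the first case of \eqref{sigma-eq} only through $\theta + u$, and therefore
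\begin{equation} \label{commute-eq}
g_t \circ \sigma_e = \sigma_e \circ g_t \qquad \text{for all $e \in \Sigma$ and $t \geq 0$.}
\end{equation}

\begin{lemma} \label{semigroup-lem}
There is a point-norm continuous semigroup $(\alpha_t)_{t \geq 0}$ of endomorphisms of $\OX$ such that $\alpha_0 = \id$ and $\alpha_t(a) = a \circ g_t$ for all $a \in A$.
\end{lemma}

\begin{proof}
If $\theta + t < j$, then \eqref{rho-eq} gives $\rho_j(g_t(y)) = \rho_j(y)$. Moreover, the clock conditions in the definitions of the sets $V_e$ are all upper bounds. Hence, whenever $g_t(y) \in V_e$, we have $y \in V_e$ and $L_e(y) = L_e(g_t(y))$. Since $g_t$ is proper, it follows that $U_t \xi := \xi \circ g_t$ lies in $X_e$ for each $\xi \in X_e$. Using \eqref{commute-eq}, we obtain
$$\langle U_t \xi, U_t \eta \rangle = \langle \xi, \eta \rangle \circ g_t \qquad \text{and} \qquad U_t(a\xi) = (a \circ g_t) \, U_t \xi.$$
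So $U_t$ extends to $X$, and the maps $\xi \mapsto S_{U_t \xi}$ and $a \mapsto a \circ g_t$ form a representation of $X$ in $\OX$. By Remark~\ref{Toeplitz-rem} this representation induces an endomorphism $\alpha_t$. The semigroup law holds on generators. Finally, $(t,y) \mapsto g_t(y)$ is continuous and proper on $[0,T] \times Y$, so $t \mapsto a \circ g_t$ and $t \mapsto \xi \circ g_t$ are norm continuous for $a \in A$ and $\xi \in X_e$. Thus $t \mapsto \alpha_t$ is point-norm continuous.
\end{proof}

Theorem~\ref{not-pi-thm} shows that the twist obstructs comparison in $\OX$. We now show that, for any given pair of elements, the obstruction disappears after a finite time.

\begin{lemma} \label{eventual-lem}
Let $a \in C_c(Y)_+$, and let $b \in A_+$ be any nonzero element.
\begin{itemize}
\item[(1)] We have $a \precsim b$ in $C^*(E)$.
\item[(2)] We have $\alpha_t(a) \precsim \alpha_t(b)$ in $\OX$ for all sufficiently large $t$.
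\end{itemize}
\end{lemma}

\begin{proof}
Let $U := \{ y : b(y) > 0 \}$. By Lemma~\ref{reach-lem}, the open sets $V_e \cap \sigma_e^{-1}(U)$ cover $Y$. Write $a$ as a finite sum $\sum_e h_e$, where $h_e \geq 0$ is continuous and has compact support in $V_e \cap \sigma_e^{-1}(U)$. Let $\xi \in X(E)$ have components $\xi_e := (h_e / (b \circ \sigma_e))^{1/2}$. Then $S_\xi^* b S_\xi = \langle \xi, b\xi \rangle = a$, which proves (1).

The open sets $\sigma_{j^-}^{-1}(U)$ also cover $Y$, again by Lemma~\ref{reach-lem}. Write $a = \sum_{j=1}^N h_j$, where $h_j \geq 0$ is continuous and has compact support in $\sigma_{j^-}^{-1}(U)$, and set $\eta_j := (h_j/(b \circ \sigma_{j^-}))^{1/2} \in C_c(Y)$. When $t$ is large, each $\eta_j \circ g_t$ has compact support in the set $\{ y : \theta < -N^2 - N \}$, which is contained in $V_{j^-}$. Since $L_{j^-}$ is trivial, we may regard $\eta_j \circ g_t$ as a vector in $X_{j^-}$. Let $\xi \in X$ be the sum of these $N$ orthogonal vectors. By \eqref{commute-eq},
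$$\langle \xi, \alpha_t(b) \xi \rangle = \sum_{j=1}^N (\eta_j^2 \circ g_t) \, (b \circ g_t \circ \sigma_{j^-}) = \sum_{j=1}^N h_j \circ g_t = \alpha_t(a).$$
This proves (2).
\end{proof}

\begin{proposition} \label{limit-prop}
Both $\varinjlim(\OX, \alpha_1)$ and $C^*(E)$ are purely infinite.
\end{proposition}

\begin{proof}
Let $x$ and $x'$ be nonzero positive elements of $\varinjlim(\OX,\alpha_1)$, and let $\epsilon > 0$. For $n$ large, we can approximate $x$ and $x'$ as closely as we like by positive elements of $\iota_n(\OX)$. By Remark~\ref{Cuntz-rem} and Lemma~\ref{support-lem}, there is then a nonzero $b \in A_+$ with $\iota_n(b) \precsim x'$. Since $C_c(Y)$ contains an approximate unit for $\OX$, we may also arrange that $\|x - \iota_n(a x_0 a)\| < \epsilon$ for some $a \in C_c(Y)_+$ and some positive $x_0 \in \OX$. Hence $(x-\epsilon)_+ \precsim \iota_n(a)$. For a sufficiently large integer $t$, Lemma~\ref{eventual-lem}(2) gives
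$$(x-\epsilon)_+ \precsim \iota_n(a) = \iota_{n+t}(\alpha_t(a)) \precsim \iota_{n+t}(\alpha_t(b)) = \iota_n(b) \precsim x'.$$
Thus $x \precsim x'$, and the limit is purely infinite.

Similarly, for nonzero positive $x, x' \in C^*(E)$ and $\epsilon > 0$, there are $a \in C_c(Y)_+$ and a nonzero $b \in A_+$ with $(x-\epsilon)_+ \precsim a$ and $b \precsim x'$. Lemma~\ref{eventual-lem}(1) completes the proof.
\end{proof}

Combining the results of the last four sections gives our main theorem.

\begin{theorem}[Pure Infiniteness Is Not a Homotopy Invariant] \label{main-thm}
Let $D$ be a Kirchberg algebra satisfying the UCT. Then $D$ is homotopy equivalent to a simple, separable, nuclear $C^*$-algebra $B$ that satisfies the UCT and is not purely infinite. More precisely:
\begin{itemize}
\item[(1)] If $D$ is stable, there are a second countable topological graph $E$ with $C^*(E) \cong D$ and a Hermitian line bundle $L$ over $E^1$ such that $X(E,L)$ satisfies Condition~(S) and one may take $B = \mathcal{O}_{X(E,L)}$.
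\item[(2)] If $D$ is unital, one may take $B$ to be a unital corner of such a Cuntz-Pimsner algebra, and all the maps and homotopies may be taken to be unital.
\end{itemize}
\end{theorem}

\begin{proof}
For (1), use \cite[Corollary~23.10.3]{Bla} to choose a nonempty, second countable, locally compact Hausdorff space $W$ with $K_{1-i}(C_0(W)) \cong K_i(D)$ for $i = 0,1$. Construct $E$, $L$, and $X = X(E,L)$ as in Section~\ref{graph-sec}. By Propositions~\ref{simple-prop} and~\ref{limit-prop}, $C^*(E)$ is a stable Kirchberg algebra that satisfies the UCT and has the $K$-groups of $D$. Hence $C^*(E) \cong D$.

By Proposition~\ref{simple-prop}, $X$ satisfies Condition~(S), and $\OX$ is a stable, simple, separable, nuclear $C^*$-algebra that satisfies the UCT and has the $K$-groups of $D$. By Theorem~\ref{not-pi-thm} it is not purely infinite. The endomorphism $\alpha_1$ is homotopic to the identity by Lemma~\ref{semigroup-lem}. So Proposition~\ref{limit-prop} and Theorem~\ref{criterion-thm} show that $\OX$ is homotopy equivalent to the stable Kirchberg algebra $\varinjlim(\OX,\alpha_1)$. This Kirchberg algebra is $KK$-equivalent to $\OX$, so it satisfies the UCT and has the $K$-groups of $D$. It is therefore isomorphic to $D$.

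For (2), apply (1) to $D \otimes \K$ to obtain a homotopy equivalence $\beta : D \otimes \K \to \OX$, and let $p := \beta(1 \otimes e_{11})$. By Lemma~\ref{corner-lem}, $B := p \OX p$ is unitally homotopy equivalent to $D$. As a nonzero corner of the simple separable $C^*$-algebra $\OX$, it is stably isomorphic to $\OX$. Thus $B$ is simple, separable, and nuclear, it satisfies the UCT, and it is not purely infinite.
\end{proof}

\begin{corollary} \label{regularity-cor}
Let $B$ be as in Theorem~\ref{main-thm}. Then every nonzero projection in $B \otimes \K$ is properly infinite, but $B$ has a nonzero hereditary subalgebra with no nonzero projections. Furthermore, $B$ is not $\mathcal{Z}$-stable and has infinite nuclear dimension.

Consequently, none of pure infiniteness, $\mathcal{Z}$-stability, finite nuclear dimension, and real rank zero is preserved by homotopy equivalence of unital, simple, separable, nuclear $C^*$-algebras satisfying the UCT.
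\end{corollary}

\begin{proof}
Let $\iota : B \otimes \K \to D \otimes \K$ and $\beta : D \otimes \K \to B \otimes \K$ be homotopy inverses. A nonzero projection $p \in B \otimes \K$ is homotopic, and hence equivalent, to $\beta(\iota(p))$. Since $\iota(p)$ is properly infinite, so is $p$. Because $B$ is not purely infinite, some nonzero hereditary subalgebra of $B$ contains no infinite projection, and therefore no nonzero projection. In particular, $B$ does not have real rank zero.

Since $B$ is simple and contains a properly infinite projection, it has no nonzero densely defined lower semicontinuous trace. A simple, separable, nuclear $C^*$-algebra with no such trace is purely infinite if it is $\mathcal{Z}$-stable \cite[Section~5]{Ror3} or has finite nuclear dimension \cite[Theorem~5.4]{WZ}. So $B$ has neither property. The last assertion follows by taking $D = \mathcal{O}_2$, which has all four properties.
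\end{proof}

\begin{remark}[Comparison with earlier examples]
The first assertion of Corollary~\ref{regularity-cor} recovers the theorem of Ma and Zheng \cite[Theorem~A]{MZ} by a different construction, and shows that such examples exist for every triple $(K_0, [1], K_1)$ with countable groups. Theorem~\ref{main-thm} gives more than this agreement at the level of projections. Every homotopy invariant functor takes the same value on $B$ and $D$, whether or not it is stable, half-exact, or compatible with inductive limits as in \cite{Tom}. For instance, for every $C^*$-algebra $C$ the homotopy classes of $*$-homomorphisms $C \to B$ correspond bijectively to those of $*$-homomorphisms $C \to D$, and likewise for maps into $C$.

Theorem~\ref{main-thm}(1) also limits the form that a pure infiniteness criterion for Cuntz-Pimsner algebras can take. The $C^*$-correspondences $X(E)$ and $X(E,L)$ have the same commutative coefficient algebra and the same underlying graph, both satisfy Condition~(S), neither has a nontrivial invariant ideal, and their Cuntz-Pimsner algebras are homotopy equivalent. Nevertheless, only one of the two algebras is purely infinite.
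\end{remark}

\section{Concluding Remarks}

Our methods leave the following two questions unanswered.

\medskip

\noindent \textbf{Question 1:} Is there a simple, separable, nuclear $C^*$-algebra that is homotopy equivalent to $\mathcal{Z}$, or to a UHF algebra, but is not $\mathcal{Z}$-stable?

\medskip

\noindent An affirmative answer would be a stably finite counterpart of Theorem~\ref{main-thm}. One could again look for an endomorphism, homotopic to the identity, whose inductive limit is $\mathcal{Z}$-stable. To complete the argument one would also need a replacement for Theorem~\ref{Kirchberg-thm}, which we applied to a codomain that is not $\mathcal{Z}$-stable.

\medskip

\noindent \textbf{Question 2:} Can one prove, without assuming the UCT, that every Kirchberg algebra is homotopy equivalent to a simple nuclear $C^*$-algebra that is not purely infinite?

\medskip

\noindent Theorem~\ref{criterion-thm} does not use the UCT. It enters Theorem~\ref{main-thm} because our coefficient algebra is commutative. If $C_0(W)$ is replaced by a noncommutative $C^*$-algebra, the line bundles in Section~\ref{Euler-sec} occur with multiplicities that grow along paths, and the count in Lemma~\ref{matching-lem}(b) is no longer sufficient.

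\end{document}
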